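\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\Bbar}{\overline{B}}
\newcommand{\cmin}{c_{\min}}
\newcommand{\cmax}{c_{\max}}
\newcommand{\jb}[1]{\langle #1\rangle}
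\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\title{Rigidity of homogeneous media for the anisotropic\\ Maxwell and elastic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A change of variables turns a homogeneous electromagnetic medium into an anisotropic medium that scatters no wave. We prove the converse. If a smooth medium, whose permittivity and permeability are unrelated positive definite tensors, gives the same plane wave measurements as the homogeneous medium around it, then one diffeomorphism makes both tensors constant. We also prove that every homogeneous elastic medium can be distinguished from all its smooth, compactly supported, fully anisotropic perturbations. No smallness, genericity or geometric condition is imposed. The proofs use coordinates built from plane waves, following Oksanen, Rakesh and Salo, and a quadratic inequality for the Laplace transform of the coefficients.
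\end{abstract}

\section{Introduction}

\subsection{The statement of the problem}

A homogeneous medium contains a bounded region whose material properties are unknown. Plane waves are sent towards this region, and they come out exactly as if the region were not there. What can be inside? For Maxwell's equations, transformation optics supplies examples: one may pull back the homogeneous medium by any diffeomorphism that is the identity outside the region. In elasticity no example is expected. To our knowledge, it has been open in both cases whether there are other smooth examples. The difficulty is that a general anisotropic medium has several wave speeds, which may cross in an arbitrary way, so the usual tools based on rays and on unique continuation are not available. We show that there are no other examples.

Throughout, $B$ is the open unit ball of $\R^n$. The dot product is complex bilinear, and for matrices it is the sum of the products of corresponding entries. We treat the two systems together, through the operator
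\begin{equation}\label{eq:L}
\cL := \rho(x)\,\pa_t^2 + D^* C(x) D ,
\end{equation}
which acts on vector fields. Here $D^*$ is the formal adjoint of $D$, and there are two cases.
\begin{itemize}
\item[(M)] $n=3$, $D=\curl$, $\rho=\ep$ and $C=\mu^{-1}$. The permittivity $\ep$ and the permeability $\mu$ are real symmetric matrices, and $\cL U=0$ is the equation for the electric field.
\item[(E)] $n\ge2$, $Du=(\nabla u+\nabla u^T)/2$, the density $\rho$ is a real scalar, and the stiffness $C$ is a real symmetric operator on the space of symmetric matrices. When $n=3$, $C$ has 21 independent components.
\end{itemize}
The background is a constant positive definite pair $(C_0,\rho_0)$, with operator $\cL_0$. We take $\rho_0=I$. This is a choice of units in case (E) and of linear coordinates in case (M), where we write $C_0=\mu_0^{-1}$. No material symmetry is assumed for $C_0$.

Define $D(\kappa)$ and $\Gamma(\kappa)$, for $\kappa\in\C^n$, by
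\[
D(e^{\kappa\cdot x}a)=e^{\kappa\cdot x}D(\kappa)a,\qquad \Gamma(\kappa):=D(\kappa)^TC_0D(\kappa).
\]
Fix a smooth real function $h$ on $\R$ which is $0$ near $-\infty$ and $1$ on $[0,\infty)$. If $\omega$ is a unit vector, $c>0$, $0\neq a\in\R^n$ and $\Gamma(\omega)a=c^2a$, then
\[
U_0(x,t):=h(t-x\cdot\omega/c)\,a
\]
solves $\cL_0U_0=0$. It is a step wave with direction $\omega$, speed $c$ and polarization $a$. We write $\cmin$ and $\cmax$ for the smallest and the largest of these speeds. The rank of $\Gamma(\omega)$ is constant, so $\cmin>0$.

Suppose $(C,\rho)=(C_0,I)$ outside $B$, and let $U$ solve the initial value problem (IVP)
\begin{equation}\label{eq:IVP}
\cL U=0\ \text{ on }\R^n\times\R,\qquad U=U_0\ \text{ for } t\ll0 .
\end{equation}
For a set $\Omega$ of unit vectors and a real number $T$, the forward map is
\[
\cF_{\Omega,T}:(C,\rho)\mapsto\big[\,U|_{\pa B\times(-\infty,T)}\,\big]_{\omega\in\Omega,\ \Gamma(\omega)a=c^2a}.
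\]
Our problem is to find all media on which $\cF_{\Omega,T}$ takes the same value as on the background.

\subsection{The results}

\begin{definition}
We call $\cL$ \textbf{admissible} if $C$ and $\rho$ are smooth and positive definite on $\R^n$ and the \textbf{contrast} $f:=(C-C_0,\rho-I)$ has compact support.
\end{definition}

For an orientation preserving diffeomorphism $\psi$ of $\R^3$ and a matrix function $\gamma$, put
\[
\psi^*\gamma:=(\det\psi')\,(\psi')^{-1}(\gamma\circ\psi)(\psi')^{-T}.
\]
The map $u\mapsto(\psi')^T(u\circ\psi)$ sends solutions for $(\ep,\mu)$ to solutions for $(\psi^*\ep,\psi^*\mu)$. So the medium $(\psi^*I,\psi^*\mu_0)$ has the data of the background whenever $\psi$ is the identity outside $B$. The first theorem is the converse.

\begin{theorem}[Invisible electromagnetic media]\label{thm:M}
In case (M), let $\cL$ be admissible with $f=0$ outside $B$. Let $\Omega$ be a nonempty open subset of the unit sphere and let $T>1/\cmin$. If $\cF_{\Omega,T}(\mu^{-1},\ep)=\cF_{\Omega,T}(\mu_0^{-1},I)$, then
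\[
\ep=\psi^*I,\qquad \mu=\psi^*\mu_0
\]
for a diffeomorphism $\psi$ of $\R^3$ which is the identity outside $B$.
\end{theorem}

In particular, a medium which is invisible in vacuum has $\ep=\mu$. In elasticity there is no freedom at all.

\begin{theorem}[Distinguishing an elastic medium from a homogeneous one]\label{thm:E}
In case (E), let $\cL$ be admissible with $f=0$ outside $B$, and let $\Omega$, $T$ be as in Theorem \ref{thm:M}. If $\cF_{\Omega,T}(C,\rho)=\cF_{\Omega,T}(C_0,1)$, then $C=C_0$ and $\rho=1$.
\end{theorem}

The contrast may be arbitrarily large, the aperture $\Omega$ may be arbitrarily small, and $T$ depends only on the background. The conclusions also hold if the Dirichlet to Neumann maps of $\cL$ and $\cL_0$ on $B$ agree over a time interval longer than $2/\cmin$. Indeed, choose $h$ with a short transition and solve $\cL U=0$ in $B$ with the Dirichlet data of $U_0$ (the tangential data in case (M)). The Neumann data match, so this solution, extended by $U_0$, solves \eqref{eq:IVP} up to a time $T>1/\cmin$.

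These are rigidity theorems: one of the two media being compared is homogeneous. We do not prove that $\cF_{\Omega,T}$ is injective, and we use infinitely many directions.

\subsection{History}

Our starting point is the article of Oksanen, Rakesh and Salo \cite{ors}; see also their Lorentzian version \cite{ors2}. They distinguish a Riemannian metric from the Euclidean one using finitely many step waves for the scalar wave equation. They show that a wave which is undistorted outside $B$ is constant behind its front. This produces harmonic functions that are linear outside $B$, and these functions are the components of the required diffeomorphism.

For Maxwell's equations, the invisible media obtained by changing variables underlie the cloaking constructions of \cite{pss}; see the survey \cite{gklu}. Uniqueness for scalar $\ep,\mu$ is due to Ola, P\"aiv\"arinta and Somersalo \cite{ops}. Kurylev, Lassas and Somersalo \cite{kls} proved uniqueness up to a diffeomorphism, from time domain data, among media in which $\mu$ is a scalar function times $\ep$. This gives Theorem \ref{thm:M}, for full boundary data, if one knows in advance that there is only one wave speed. The fixed frequency results of Kenig, Salo and Uhlmann \cite{ksu} make the same assumption. For unrelated $\ep$ and $\mu$ there are results at the boundary \cite{ht}, and Krupchyk, Kurylev and Lassas \cite{kkl} recovered Betti numbers. The latter authors name the lack of unique continuation theorems as the main obstacle to going further. The recent preprint \cite{oai} announces uniqueness in the smooth anisotropic Calder\'on problem. That result concerns one tensor at a time, so it could at best flatten $\ep$ and $\mu$ by two unrelated diffeomorphisms. We do not use it.

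For isotropic elasticity, the wave speeds were recovered under geometric conditions in \cite{rac,suv}. Ilmavirta, Saksala and Yan \cite{isy} proved that homogeneous isotropic media are rigid among isotropic media, and Diao, Dong, Durdiev and Zhou \cite{dddz} obtained global uniqueness within the isotropic class. For anisotropic media there is uniqueness in certain piecewise analytic or piecewise constant classes \cite{dnz,cno}, and generic determination at the boundary \cite{issw}. The work closest to Theorem \ref{thm:E} is that of Lassas, Ma, Oksanen, Salo and Zhai \cite{lmosz}, which also builds on \cite{ors}. They show that the \emph{linearized} forward map at a homogeneous isotropic medium in $\R^3$ is injective on anisotropic perturbations, and they need only nine incoming waves. Their nonlinear result is for small isotropic perturbations. With more directions, Theorem \ref{thm:E} treats the nonlinear problem for anisotropic perturbations of any size, and for every homogeneous background.

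From \cite{ors} we keep the plan of showing that the wave becomes static and extracting harmonic coordinates from it. In \cite{ors} the coordinates are arrival times, and their flatness comes from the eikonal equation. Here they are electrostatic potentials, and a different reason for flatness is needed. We test the equation against pairs of exponentials, as Calder\'on did \cite{cal}, chosen so that both decay into the support of $f$. This bounds the Laplace transform of $f$ at one rate of decay by a product of two norms of $f$ at smaller rates, and iterating the bound moves the edge of the support inwards. Playing a quadratic remainder against a linear estimate by interpolation is an idea of Stefanov and Uhlmann \cite{su}, who use it for small perturbations. In our argument the smallness comes from the fact that a smooth function is flat at the edge of its support. The linear algebra uses the matrices of Stroh \cite{stroh} and Berreman \cite{ber}.

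\subsection{Organization}

In Section 2 we draw the first consequences of the data and prove a spanning property of exponential solutions. The theorems are proved in Section 3. Appendix A contains an algebraic computation for layered perturbations, and Appendix B contains the iteration.

\section{Exponential solutions and the well-posedness of the IVP}

\subsection{Notation}

We write $\jb{\xi}=(1+|\xi|^2)^{1/2}$, $\|\cdot\|$ for the norm of $L^2(\R^n)$, and $\lesssim$ for an inequality up to a constant factor. Let $\cX$ be the complexification of the finite dimensional space in which contrasts take values. Its elements are written $X=(X_C,X_\rho)$. For $\zeta\in\C^n$ put
\[
\hat f(\zeta):=\int e^{\zeta\cdot x}f(x)\,dx\in\cX,\qquad
G(\zeta)X:=\begin{cases}X_\rho\,\zeta&\text{in case (M)},\\ 0&\text{in case (E)}.\end{cases}
\]
Let $\cH$ be the Hilbert space of $w\in L^2(\R^n;\C^n)$ with $Dw\in L^2$. Test functions are dense in it. For $\la\in\C$ define the bilinear forms
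\[
b(u,v):=\int CDu\cdot Dv+\la\rho u\cdot v,\qquad
b_f(u,v):=\int (C-C_0)Du\cdot Dv+\la(\rho-I)u\cdot v .
\]
Looking first at the imaginary part and then at the real part of $b(w,\bar w)$ gives
\begin{equation}\label{eq:coercive}
|\im\la|\,\|w\|_\cH^2\lesssim(1+|\la|)\,|b(w,\bar w)|,\qquad w\in\cH .
\end{equation}

\subsection{Exponential solutions}

Take the polynomial $\det(\la-\Gamma(\kappa))$, divide it by $\la$ in case (M), and remove repeated factors. Call the result $m(\kappa,\la)$. It has real coefficients, is monic in $\la$ of some degree $d$, and satisfies $m(z\kappa,z^2\la)=z^{2d}m(\kappa,\la)$. Its discriminant in $\la$ is not identically zero. For real $\kappa\ne0$ its roots are the positive eigenvalues of the symmetric matrix $\Gamma=\Gamma(\kappa)$. Hence $\Gamma\,m(\kappa,\Gamma)=0$ for real $\kappa$, and so for all $\kappa$. Define the matrix polynomial
\[
\Pi(\kappa,\la):=\Gamma\,\frac{m(\kappa,\la)-m(\kappa,\Gamma)}{\la-\Gamma},
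\]
where the quotient is a division of polynomials. Then $(\la-\Gamma)\Pi=m(\kappa,\la)\Gamma$. So if $m(\kappa,\la)=0$ and $a$ is in the range of $\Pi(\kappa,\la)$, the field
\begin{equation}\label{eq:u0}
u_0=e^{\kappa\cdot x}a\qquad\text{satisfies}\qquad(\la+D^*C_0D)u_0=0 .
\end{equation}
The matrix $\Pi$ has the same homogeneity as $m$. If $\kappa\neq0$ is real and $\la$ is a simple root of $m(\kappa,\cdot)$, the range of $\Pi(\kappa,\la)$ is the whole $\la$-eigenspace of $\Gamma(\kappa)$.

We will need the inequality
\begin{equation}\label{eq:hyp}
|\re s|\le\cmax|\re\kappa|\qquad\text{if } m(\kappa,s^2)=0 .
\end{equation}
To see it, let $J(\kappa)=C_0^{1/2}D(\kappa)$. If $s\ne0$, then $s$ is an eigenvalue of
$\left(\begin{smallmatrix}0&J(\kappa)^T\\ J(\kappa)&0\end{smallmatrix}\right)$.
The Hermitian part of this matrix is its value at $\re\kappa$, which has norm at most $\cmax|\re\kappa|$.

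\begin{definition}
An admissible $\cL$ is \textbf{transparent} if, for every $u_0$ as in \eqref{eq:u0} with $\im\la\ne0$, there is a compactly supported $w\in\cH$ such that $(\la\rho+D^*CD)(u_0+w)=0$.
\end{definition}

Transparency is preserved by translations. In case (M) it is also preserved when the medium is pulled back by a diffeomorphism equal to the identity outside a compact set.

\subsection{The IVP and the field behind the front}

For $W=U-U_0$, the IVP \eqref{eq:IVP} reads $\cL W=-(\cL-\cL_0)U_0$, with $W=0$ for $t\ll0$. The source is smooth, is compactly supported in $x$, and vanishes for $t\ll0$. This is a symmetric hyperbolic system for $(\pa_tW,CDW)$. By \cite{fri} it has a unique solution, which is smooth and propagates with finite speed. So $\cF_{\Omega,T}$ is well defined.

\begin{proposition}[Undistorted waves]\label{prop:static}
Under the hypotheses of Theorem \ref{thm:M} or Theorem \ref{thm:E}, the following holds.
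\begin{enumerate}[(a)]
\item For each incoming wave with $\omega\in\Omega$, we have $W=0$ outside $B$ at all times. Moreover $\pa_tW=0$ and $DW=0$ for $t\ge1/\cmin$.
\item In case (M) there are $\varphi_1,\varphi_2,\varphi_3\in C^\infty(\R^3)$ with $\dv(\ep\nabla\varphi_j)=0$ on $\R^3$ and $\varphi_j=x_j$ outside $B$.
\item $\cL$ is transparent.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Outside $B$ we have $\cL_0W=0$, and $W=0$ on $\pa B$ for $t<T$. So the energy of $W$ outside $B$ is constant for $t<T$, and $W=0$ there. Hence $U$ and $U_0$ agree to all orders on $\pa B\times(-\infty,T)$. The energies
\[
\int_B\rho\,\pa_tU\cdot\pa_tU+CDU\cdot DU,\qquad \int_B|\pa_tU_0|^2+C_0DU_0\cdot DU_0
\]
therefore have the same flux through $\pa B$. Both vanish for $t\ll0$, so they are equal for $t<T$.

For $t\ge1/\cmin$ we have $U_0=a$ on $\Bbar$, and the second energy is zero. Thus $\pa_tW=0$ and $DW=0$ on $\R^n$ for $1/\cmin\le t<T$. Also $\cL W=0$ for $t\ge1/\cmin$, so conservation of energy extends this to all later times.

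(b) Applying $\dv$ to $\cL U=0$ gives $\pa_t^2\dv(\ep U)=0$. Since $a\cdot\omega=0$, we have $\dv(\ep U)=0$ for $t\ll0$, hence for all $t$. Consider $E=a+W(\cdot,1/\cmin)$. It equals $U(\cdot,1/\cmin)$ in $B$ and $a$ outside $B$, so $\dv(\ep E)=0$. By (a), $\curl E=0$. Hence $E=\nabla\varphi$, and we can normalize $\varphi$ so that $\varphi=a\cdot x$ outside $B$. The polarizations belonging to $\omega$ span $\omega^\perp$, so those belonging to $\Omega$ span $\R^3$. Linear combinations of the functions $\varphi$ give the $\varphi_j$.

(c) Let $\kappa,a\in\C^n$ and $\la\in\C\setminus\R$. By \eqref{eq:coercive} and the Lax--Milgram lemma, there is a unique $w=w(\kappa,\la,a)\in\cH$ with
\begin{equation}\label{eq:w}
b(w,v)=-b_f(e^{\kappa\cdot x}a,v),\qquad v\in\cH .
\end{equation}
It is holomorphic in $(\kappa,\la)$ and linear in $a$. For $u_0$ as in \eqref{eq:u0}, equation \eqref{eq:w} says that $(\la\rho+D^*CD)(u_0+w)=0$. We show that $w$ then vanishes outside $B$.

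Take an incoming wave with $\omega\in\Omega$. By (a), $\pa_tW$ has compact support in $\Bbar\times\R$. The entire function $k(s)=\int e^{-st}h'(t)\,dt$ has $k(0)=1$, and
\[
\int e^{-st}\pa_tU_0\,dt=k(s)\,e^{-sx\cdot\omega/c}a .
\]
Taking the Laplace transform of $\cL\pa_tU=0$, we find
\[
k(s)\,w(-s\omega/c,s^2,a)=\int e^{-st}\pa_tW\,dt,\qquad s^2\notin\R .
\]
The zeros of $k$ are isolated, so $w(-s\omega/c,s^2,a)$ vanishes outside $B$ for all such $s$.

Fix $s$ and $z\in\R^n$, and let $Y=\{y\in\C^n:m(y,1)=0\}$. The entire function
\begin{equation}\label{eq:ext}
y\mapsto w\big(-sy,s^2,\Pi(y,1)z\big)\big|_{\R^n\setminus B}
\end{equation}
vanishes at the real points $y$ of $Y$ with $y/|y|\in\Omega$. Let $m_1$ be an irreducible factor of $m(\cdot,1)$. For every unit vector $\omega$, the polynomial $t\mapsto m_1(t\omega)$ has full degree and its roots are real and nonzero, because this is true of $m(t\omega,1)$. The number of positive roots is therefore constant on the sphere. Replacing $\omega$ by $-\omega$ shows that it is half the degree.

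Choose $\omega\in\Omega$ such that $m(\omega,\cdot)$ has simple roots. Then $\{m_1=0\}$ contains a point $t\omega$ with $t>0$, and near this point $Y$ is the complexification of a smooth real hypersurface. So \eqref{eq:ext} vanishes on a nonempty open subset of $\{m_1=0\}$, and by irreducibility on all of it. Hence \eqref{eq:ext} vanishes on $Y$. Every zero $(\kappa,\la)$ of $m$ with $\la\notin\R$ has the form $(-sy,s^2)$ with $y\in Y$, so (c) follows.
\end{proof}

\subsection{The spanning condition}

This subsection concerns only the background. A \textbf{pair} is a triple $(\kappa,\kappa',\la)$ with $m(\kappa,\la)=m(\kappa',\la)=0$. It represents two exponential solutions with a common frequency. For $X\in\cX$ define
\[
\beta_X(\kappa,\kappa',\la):=\Pi(\kappa',\la)^T\big[D(\kappa')^TX_CD(\kappa)+\la X_\rho\big]\Pi(\kappa,\la).
\]
If $u_0=e^{\kappa\cdot x}\Pi(\kappa,\la)z$ and $v_0=e^{\kappa'\cdot x}\Pi(\kappa',\la)z'$, then
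\begin{equation}\label{eq:born}
b_f(u_0,v_0)=\beta_{\hat f(\kappa+\kappa')}(\kappa,\kappa',\la)\,z\cdot z' .
\end{equation}
The set of pairs at which $\beta_X$ vanishes is invariant under $(\kappa,\kappa',\la)\mapsto(s\kappa,s\kappa',s^2\la)$ for $s\neq0$.

Let $\nu$ be a real unit vector for which the roots $c_1^2,\dots,c_d^2$ of $m(\nu,\cdot)$ are simple, with $c_i>0$. In a complex conic neighborhood of $\nu$, the roots of $m(\kappa,\cdot)$ are holomorphic functions $\la_i(\kappa)$, homogeneous of degree two, with $\la_i(\nu)=c_i^2$. We decompose vectors as $\kappa=\eta+p\nu$ with $\eta\cdot\nu=0$, and write $\zeta_\perp=\zeta-(\zeta\cdot\nu)\nu$. Consider the equation
\[
\la_i(\eta+p\nu)=\la_j(\zeta-\eta-p\nu).
\]
At $(\eta,\zeta)=(0,\nu)$ it reads $c_i^2p^2=c_j^2(1-p)^2$, which has the simple root $p=c_j/(c_i+c_j)$. For nearby $(\eta,\zeta)$ there is thus a unique nearby root $p_{ij}(\eta,\zeta)$, and it is holomorphic. With $\kappa=\eta+p_{ij}\nu$, we call $(\kappa,\zeta-\kappa,\la_i(\kappa))$ a \textbf{reflected pair}.

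\begin{lemma}\label{lem:reflected}
Almost every unit vector $\nu$ has the following property. If $G(\nu)X=0$, and $\beta_X$ vanishes at all reflected pairs with $\zeta=\nu$ and $\eta$ in some neighborhood of $0$, then $X=0$.
\end{lemma}

The lemma is proved in Appendix A. We fix such a $\nu$ for the rest of Sections 2 and 3, and put
\[
\theta:=\frac{\cmin}{4\cmax},\qquad \cZ:=\{\tau\nu+i\xi:\tau>0,\ \xi\in\R^n\}.
\]
For $\zeta=\tau\nu+i\xi\in\cZ$, let $\cA(\zeta)$ be the set of pairs with
\[
\kappa+\kappa'=\zeta,\qquad\im\la\ne0,\qquad \dist\big(\re\kappa,\{t\tau\nu:\theta\le t\le1-\theta\}\big)<1 .
\]
For large $\tau$, both exponentials of such a pair decay in the direction $-\nu$, and each carries a definite share of the total rate $\tau$. Define a seminorm on $\cX$ by
\[
|X|_\zeta:=|G(\zeta)X|+\sup_{\cA(\zeta)}\frac{|\im\la|\,|\beta_X(\kappa,\kappa',\la)|}{(1+|\kappa|+|\kappa'|)^{4d+6}},
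\]
where an empty supremum is $0$. It is finite because $|\la|\lesssim|\kappa|^2$ and $|\Pi(\kappa,\la)|\lesssim|\kappa|^{2d}$ on the zero set of $m$. The next proposition says that the pairs in $\cA(\zeta)$ see all of $X$.

\begin{proposition}\label{prop:span}
There are a nonzero polynomial $q(\xi,\tau)$ and an integer $N\geq0$ such that
\[
|q(\xi,\tau)|\,|X|\lesssim\tau^N\jb{\xi}^N|X|_{\tau\nu+i\xi},\qquad X\in\cX,\ \xi\in\R^n,\ \tau\ge1 .
\]
\end{proposition}

\begin{proof}
We first show that $|\cdot|_\zeta$ is a norm for a dense set of $\zeta\in\cZ$. The idea is to continue the reflected pairs analytically from $\nu$ to $\zeta$. They may leave $\cA(\zeta)$, but a count of roots shows that the irreducible varieties containing them still meet $\cA(\zeta)$.

\medskip\noindent\underline{The resultant.}
Let $r(\kappa;\zeta)$ be the resultant, in $\la$, of $m(\kappa,\la)$ and $m(\zeta-\kappa,\la)$. For $\kappa=\eta+p\nu$ and large $p$ it is the product of the differences $\la_i(\kappa)-\la_j(\kappa-\zeta)$. These equal $(c_i^2-c_j^2)p^2+O(p)$ if $i\ne j$, and $p\,\nabla\la_i(\nu)\cdot\zeta+O(1)$ if $i=j$. So the leading coefficient of $r$ as a polynomial in $p$ is
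\[
r_0(\zeta)=\prod_{i\ne j}(c_i^2-c_j^2)\prod_i\nabla\la_i(\nu)\cdot\zeta .
\]
It does not depend on $\eta$, and $r_0(\nu)\ne0$ because $\nabla\la_i(\nu)\cdot\nu=2c_i^2$.

Write $\tau=\re\zeta\cdot\nu$, and consider the convex open set $\cC=\{\zeta\in\C^n:|\re\zeta_\perp|<\theta\tau\}$, which contains $\cZ$. We claim that for $\zeta\in\cC$,
\begin{equation}\label{eq:lines}
r(p\nu;\zeta)\ne0\ \text{ if }\re p=(1-\theta)\tau,\qquad
r(\zeta_\perp+p\nu;\zeta)\ne0\ \text{ if }\re p=\theta\tau .
\end{equation}
If the first statement failed, then $m(\zeta-p\nu,c_i^2p^2)=0$ for some $i$. By \eqref{eq:hyp} we would have $\cmin(1-\theta)\tau\le2\theta\tau\cmax=\cmin\tau/2$, which is false since $\theta\le1/4$. The second statement follows by exchanging $\kappa$ and $\zeta-\kappa$.

At $(\eta,\zeta)=(0,\nu)$ the roots $p$ of $r$ are the numbers $c_j/(c_i+c_j)\in[2\theta,1-2\theta]$ and, for $i\ne j$, the numbers $c_j/(c_j-c_i)\notin[0,1]$. So we can choose balls $\cO_1\ni0$ and $\cO_2\ni\nu$, with $\cO_2\subset\cC$ and $\zeta_\perp\in\cO_1$ for $\zeta\in\cO_2$, such that for $(\eta,\zeta)\in\cO_1\times\cO_2$:
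\begin{itemize}
\item $r_0(\zeta)\neq0$, and $r$ has no root $p$ on the boundary of the strip $\theta\tau\le\re p\le(1-\theta)\tau$;
\item all the $p_{ij}(\eta,\zeta)$ lie inside this strip;
\item the $\la$-component of each reflected pair has nonzero $\zeta$-derivative in the direction $\nu$.
\end{itemize}
The last condition can be met because this component is a nonzero multiple of $s^2$ at $(\eta,\zeta)=(0,s\nu)$.

By Lemma \ref{lem:reflected} we can select finitely many reflected pairs $(\kappa^l(\zeta),\zeta-\kappa^l(\zeta),\la^l(\zeta))$, each with a fixed $\eta\in\cO_1$, such that the linear map
\begin{equation}\label{eq:finite}
X\mapsto\Big(G(\zeta)X,\ \big[\beta_X(\kappa^l(\zeta),\zeta-\kappa^l(\zeta),\la^l(\zeta))\big]_l\Big)
\end{equation}
is injective at $\zeta=\nu$. Let $\Delta(\zeta)$ be a maximal minor of this map with $\Delta(\nu)\ne0$. The functions $\kappa^l$, $\la^l$ and $\Delta$ are algebraic.

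\medskip\noindent\underline{Counting roots.}
Factor $r/r_0$ into irreducible polynomials $r_1(\kappa;\zeta),r_2(\kappa;\zeta),\dots$ in $\kappa$, over the algebraic closure of $\C(\zeta)$. We take them monic in $p$. By the Bertini--Noether theorem \cite{fj}, an absolutely irreducible polynomial stays irreducible when its parameters are specialized outside a proper algebraic subset. So there is a proper algebraic subset $\Sigma$ of $\C^n$, containing $\{r_0=0\}$, with two properties. All the algebraic functions introduced so far continue analytically along every path avoiding $\Sigma$. Moreover, for $\zeta\notin\Sigma$ every branch of $r_k(\cdot\,;\zeta)$ is irreducible over $\C$.

Fix $\zeta_0\in\cO_2\setminus\Sigma$ and a factorization by germs $r_k$ at $\zeta_0$. Call $k$ \emph{active} if $r_k(\kappa^l(\zeta);\zeta)\equiv0$ for some $l$. Counting with multiplicity, define
\begin{align*}
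n_k^+(\zeta)&:=\#\{p:\ r_k(p\nu;\zeta)=0,\ \re p>(1-\theta)\tau\},\\
n_k^-(\zeta)&:=\#\{p:\ r_k(\zeta_\perp+p\nu;\zeta)=0,\ \re p<\theta\tau\}.
\end{align*}
At $\zeta_0$, the numbers of roots of $r_k(\eta+p\nu;\zeta_0)$ to the left of, inside, and to the right of the strip do not depend on $\eta\in\cO_1$. An active factor has a root inside the strip for some $\eta\in\cO_1$. Hence
\begin{equation}\label{eq:count}
n_k^+(\zeta)+n_k^-(\zeta)<\deg_pr_k\qquad\text{for active }k
\end{equation}
holds at $\zeta_0$. By \eqref{eq:lines}, the numbers $n_k^\pm$ stay constant along any path in $\cC\setminus\Sigma$, and so \eqref{eq:count} persists.

The set $\cC\setminus\Sigma$ is connected. We may therefore continue everything to a neighborhood of any given $\zeta_*\in\cZ\setminus\Sigma$. A holomorphic function on a connected open set which vanishes on a nonempty open subset of $\cZ$ is zero. So $\cZ\setminus\Sigma$ is dense in $\cZ$, and for a dense set of $\zeta\in\cZ$ near $\zeta_*$ we have
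\begin{equation}\label{eq:generic}
\Delta(\zeta)\ne0,\qquad r_k(\kappa^l(\zeta);\zeta)\ne0\ \text{ for all $l$ and all inactive }k,\qquad \im\la^l(\zeta)\ne0\ \text{ for all }l .
\end{equation}
For the last condition, note that $\cZ$ is a union of complex half-planes parallel to $\nu$. If $\la^l$ were real on an open subset of $\cZ$, its derivative in the direction $\nu$ would vanish there, hence identically. This was excluded above.

Fix $\zeta$ as in \eqref{eq:generic}, and let $k$ be active. Move $\eta$ along the segment from $0$ to $\zeta_\perp$, which consists of purely imaginary vectors. If $r_k(\eta+p\nu;\zeta)$ never had a root in the closed strip, it would have $n_k^+$ roots on the right and $n_k^-$ roots on the left throughout. This contradicts \eqref{eq:count}. So
\begin{equation}\label{eq:hit}
r_k(\cdot\,;\zeta)\text{ has a zero $\kappa$ with }\re\kappa=t\tau\nu\text{ for some }t\in[\theta,1-\theta].
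\end{equation}

\medskip\noindent\underline{The seminorm is a norm.}
Keep this $\zeta$, and suppose $|X|_\zeta=0$. For a given $l$, let $\cW$ be an irreducible component of
\[
\{(\kappa,\la)\in\C^{n+1}:m(\kappa,\la)=m(\zeta-\kappa,\la)=0\}
\]
containing $(\kappa^l(\zeta),\la^l(\zeta))$. Its dimension is at least $n-1$. Since $m$ is monic, the projection $(\kappa,\la)\mapsto\kappa$ is a finite map on $\cW$. The image is thus an irreducible hypersurface contained in $\{r=0\}$, that is, one of the sets $\{r_k=0\}$. By \eqref{eq:generic}, this $k$ is active.

By \eqref{eq:hit}, the distance condition in the definition of $\cA(\zeta)$ holds on a nonempty open subset of $\cW$. The condition $\im\la\ne0$ holds on a dense open subset of $\cW$, since otherwise $\la$ would be a real constant on $\cW$, contrary to \eqref{eq:generic}. So the polynomial $\beta_X(\kappa,\zeta-\kappa,\la)$ vanishes on a nonempty open subset of $\cW$, and therefore on $\cW$. It follows that $X$ is in the kernel of \eqref{eq:finite}. Since $\Delta(\zeta)\ne0$, we get $X=0$.

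\medskip\noindent\underline{The polynomial bound.}
Let
\[
\sigma(\xi,\tau):=\min\Big\{1,\ \min_{|X|=1}|X|_{\tau\nu+i\xi}\Big\},\qquad \xi\in\R^n,\ \tau>0 .
\]
This function is semialgebraic by the Tarski--Seidenberg theorem, and we have shown that it is positive on a dense set. A semialgebraic set with empty interior lies in the zero set of a nonzero polynomial \cite[Chapter 2]{bcr}. Apply this to the zero set of $\sigma$ and to its graph. We obtain a nonzero polynomial $q_0$ vanishing wherever $\sigma=0$, and a relation $\sum_{j=j_0}^{j_1}a_j(\xi,\tau)\sigma^j=0$ with polynomial coefficients and $a_{j_0}\not\equiv0$. Where $\sigma>0$, this relation gives $|a_{j_0}|\le\sigma\sum_{j>j_0}|a_j|$. The proposition follows with $q=q_0a_{j_0}$.
\end{proof}

\section{Proofs of the theorems}

Both theorems rest on the following statement, which takes the place of unique continuation. Here $\dv\ep$ is the vector of divergences of the columns of $\ep$.

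\begin{proposition}\label{prop:main}
Let $\cL$ be admissible and transparent, and suppose $f=0$ on the half-space $x\cdot\nu\ge\ell$. In case (M), suppose also that $\dv\ep=0$ on $x\cdot\nu>\ell-\delta$ for some $\delta>0$. Then $f=0$ on $x\cdot\nu>\ell-\delta'$ for some $\delta'>0$.
\end{proposition}

We deduce the theorems first, and prove the proposition in Section \ref{sec:main}.

\subsection{Proof of Theorem \ref{thm:M}}

With the functions of Proposition \ref{prop:static}(b), define
\[
\psi:=(\varphi_1,\varphi_2,\varphi_3),\qquad\varphi:=\nu\cdot\psi .
\]
The map $\psi$ is the identity outside $B$, so it is proper and has degree one. Let $\cG$ be the closed set on which
\[
\det\psi'=\det\ep,\qquad\psi'\ep(\psi')^T=(\det\ep)\,I,\qquad\psi'\mu(\psi')^T=(\det\ep)\,\mu_0 .
\]
Equivalently, $\cG$ consists of the points where $\det\psi'>0$, $\ep=\psi^*I$ and $\mu=\psi^*\mu_0$. It contains $\R^3\setminus B$. If $\cG=\R^3$, then $\psi$ is a proper local diffeomorphism of $\R^3$, hence a diffeomorphism by Hadamard's theorem, and we are done. So we suppose that $\cG\ne\R^3$ and put
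\[
\ell:=\sup\{\varphi(x):x\notin\cG\}.
\]

We first show that $\psi$ gives coordinates slightly beyond the level $\ell$. The function $\varphi$ is a nonconstant solution of the scalar elliptic equation $\dv(\ep\nabla\varphi)=0$. By Aronszajn's theorem \cite{aro} it is not constant on any open set, so by the strong maximum principle it has no local maximum. Hence $\{\varphi\ge\ell\}$ is the closure of $\{\varphi>\ell\}$, and it lies in $\cG$. The set $\{\det\psi'\le0\}$ is compact and disjoint from $\cG$. So there is a $\delta>0$ with $\det\psi'>0$ on $\{\varphi>\ell-3\delta\}$. This set is the full preimage under $\psi$ of the half-space
\[
H:=\{y:y\cdot\nu>\ell-3\delta\}.
\]
Since $\psi$ has degree one, every point of $H$ has exactly one preimage. Thus $\psi$ has a smooth inverse $\Theta:H\to\{\varphi>\ell-3\delta\}$, and $\Theta(y)=y$ for $y\in H\setminus B$.

Next we extend part of $\Theta$ to a diffeomorphism of $\R^3$. Choose $t_1>0$ so large that $H+t_1\nu$ misses $B$, and put
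\[
\Theta_t(y):=\Theta(y+t\nu)-t\nu,\qquad y\in H,\quad 0\le t\le t_1 .
\]
These are open embeddings, equal to the identity for $|y|>t_1+1$, and $\Theta_{t_1}$ is the identity. Take a smooth function $\chi$ which is $0$ on $(-\infty,\ell-2\delta]$ and $1$ on $[\ell-\delta,\infty)$. Consider the time dependent vector field whose value at $\Theta_t(y)$ is $\chi(y\cdot\nu)\,\pa_t\Theta_t(y)$. Extended by zero, it is smooth and compactly supported. Its flow from time $t_1$ to time $0$ is a diffeomorphism $\Psi$ of $\R^3$ which is the identity outside a compact set, and $\Psi=\Theta$ on $y\cdot\nu\ge\ell-\delta$.

The medium $(\tilde\ep,\tilde\mu)=(\Psi^*\ep,\Psi^*\mu)$ is admissible, and it is transparent by Proposition \ref{prop:static}(c). It equals $(I,\mu_0)$ on $y\cdot\nu\ge\ell$, because $\{\varphi\ge\ell\}\subset\cG$. The functions $\varphi_j\circ\Psi$ solve $\dv(\tilde\ep\,\nabla(\varphi_j\circ\Psi))=0$, and they equal $y_j$ on $y\cdot\nu>\ell-\delta$. So $\dv\tilde\ep=0$ on that half-space.

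By Proposition \ref{prop:main}, $(\tilde\ep,\tilde\mu)=(I,\mu_0)$ on $y\cdot\nu>\ell-\delta'$ for some $\delta'\in(0,\delta)$. This means that $\{\varphi>\ell-\delta'\}\subset\cG$, which contradicts the definition of $\ell$. \qed

\subsection{Proof of Theorem \ref{thm:E}}

By Proposition \ref{prop:static}(c), $\cL$ is transparent. If $f\not\equiv0$, let $\ell$ be the maximum of $x\cdot\nu$ on the support of $f$. Then $f=0$ on $x\cdot\nu\ge\ell$, and Proposition \ref{prop:main} contradicts the choice of $\ell$. \qed

\subsection{Proof of Proposition \ref{prop:main}}\label{sec:main}

After a translation we may take $\ell=0$. In case (E), put $\delta=1$. The main step is the following estimate, valid for every pair:
\begin{equation}\label{eq:quad}
|\im\la|\,\big|\beta_{\hat f(\kappa+\kappa')}(\kappa,\kappa',\la)\big|
\lesssim(1+|\kappa|+|\kappa'|)^{4d+6}\,\|e^{\kappa\cdot x}f\|\,\|e^{\kappa'\cdot x}f\| .
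\end{equation}
Its left side is linear in $f$ and its right side is quadratic.

\medskip\noindent\underline{Proof of \eqref{eq:quad}.}
We may assume $\im\la\ne0$. Let $u_0,v_0$ be as in \eqref{eq:born}, with $|z|=|z'|=1$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:CS}
|b_f(u_0,v)|\lesssim(1+|\kappa|)^{2d+2}\,\|e^{\kappa\cdot x}f\|\,\|v\|_\cH,\qquad v\in\cH,
\end{equation}
and likewise for $v_0$. By transparency, the solution $w$ of \eqref{eq:w} belonging to $u_0$ has compact support. Taking $v=\bar w$ in \eqref{eq:w} and using \eqref{eq:coercive} and \eqref{eq:CS}, we get
\begin{equation}\label{eq:wbound}
|\im\la|\,\|w\|_\cH\lesssim(1+|\kappa|)^{2d+4}\,\|e^{\kappa\cdot x}f\| .
\end{equation}
Now take for $v$ the field $v_0$, cut off outside a neighborhood of the supports of $w$ and $f$. Since $v_0$ solves the background equation and $w$ has compact support,
\[
\int C_0Dw\cdot Dv_0+\la\,w\cdot v_0=0 .
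\]
So \eqref{eq:w} becomes
\[
b_f(u_0,v_0)=-b_f(w,v_0).
\]
We bound the right side by \eqref{eq:CS} for $v_0$ and by \eqref{eq:wbound}. In view of \eqref{eq:born}, this proves \eqref{eq:quad}.

\medskip\noindent\underline{The inequality for the Laplace transform.}
Put
\[
M(t):=\|e^{t\,x\cdot\nu}f\|,\qquad\vartheta:=1-\theta .
\]
Let $\zeta=\tau\nu+i\xi$ with $\tau\ge1$, and take a pair in $\cA(\zeta)$. For some $t\in[\theta,\vartheta]$, the vectors $\re\kappa$ and $\re\kappa'$ are within distance $1$ of $t\tau\nu$ and $(1-t)\tau\nu$. H\"older's inequality gives $M(s\tau)\le M(0)^{1-s/\vartheta}M(\vartheta\tau)^{s/\vartheta}$ for $0\le s\le\vartheta$. We apply this with $s=t$ and with $s=1-t$. Since $f$ has compact support,
\[
\|e^{\kappa\cdot x}f\|\,\|e^{\kappa'\cdot x}f\|\lesssim M(t\tau)\,M((1-t)\tau)\lesssim M(\vartheta\tau)^{1/\vartheta}.
\]
In case (M), an integration by parts also gives
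\[
|G(\zeta)\hat f(\zeta)|=\Big|\int e^{\zeta\cdot x}\dv\ep\,dx\Big|\lesssim e^{-\delta\tau}.
\]
Together with \eqref{eq:quad}, these bounds show that $|\hat f(\zeta)|_\zeta\lesssim M(\vartheta\tau)^{1/\vartheta}+e^{-\delta\tau}$. By Proposition \ref{prop:span},
\begin{equation}\label{eq:key}
|q(\xi,\tau)\,\hat f(\tau\nu+i\xi)|\lesssim\tau^N\jb{\xi}^N\Big(M(\vartheta\tau)^{1/\vartheta}+e^{-\delta\tau}\Big),\qquad\xi\in\R^n,\ \tau\ge1 .
\end{equation}
The conclusion now follows from Proposition \ref{prop:support}. \qed

\appendix

\section{The linearized problem for layered perturbations}

We prove Lemma \ref{lem:reflected}. Physically, its hypothesis says that a perturbation of the background in the direction $X$, layered perpendicular to $\nu$, reflects nothing to first order near normal incidence.

\subsection*{The choice of $\nu$}

Let $\nu$ be a unit vector such that $m(\nu,\cdot)$ has simple roots, and let $\eta\ne0$ be real and orthogonal to $\nu$. By Rellich's theorem \cite[Chapter II]{kato}, the eigenvalues of a real symmetric matrix depending analytically on one real parameter can be numbered so that they are analytic. So the roots of $m(\eta+p\nu,\cdot)$ are $d$ distinct, positive, analytic and semialgebraic functions $\ell_1(p),\dots,\ell_d(p)$ on $\R$. Each is monotone for large $|p|$ and tends to $+\infty$ as $p\to\pm\infty$. We claim that for almost every $\nu$, and almost every $\eta\perp\nu$,
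\begin{equation}\label{eq:minima}
\text{the numbers }\min\ell_1,\dots,\min\ell_d\text{ are distinct.}
\end{equation}

By scaling we may take $|\eta|=1$. Fix a two dimensional subspace of $\R^n$ on which the discriminant of $m$ is not identically zero, and let $(\nu,\eta)$ be an orthonormal basis of it. In this plane $m(y,1)=0$ is a reduced algebraic curve. Its real points form a bounded set, and $p\mapsto(\eta+p\nu)/\sqrt{\ell_i(p)}$ parametrizes a smooth analytic branch. If $\min\ell_i=\min\ell_j$ with $i\ne j$, then a line parallel to $\nu$ is tangent to two different local branches. Only finitely many lines have this property. Indeed, by biduality \cite[Chapter 1]{gkz}, an irreducible plane curve other than a line is birational to its dual curve and is determined by it. So only finitely many $\nu$ in the plane are exceptional, and the claim follows from Fubini's theorem.

Fix a $\nu$ such that \eqref{eq:minima} holds for almost every $\eta$, and let $X$ satisfy the hypotheses of the lemma.

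\subsection*{From reflection to transmission}

Fix $\eta$ satisfying \eqref{eq:minima}. For large $\la>0$, the equation $m(\eta+p\nu,\la)=0$ has $2d$ distinct real roots $p\sim\pm\sqrt\la/c_i$. We show that for large $\la$,
\begin{equation}\label{eq:all}
\beta_X(\eta+p\nu,\,-\eta-\tilde p\nu,\,\la)=0\qquad\text{for any two distinct roots }p,\tilde p .
\end{equation}
Suppose first that $p\sim\pm\sqrt\la/c_i$ and $\tilde p\sim\mp\sqrt\la/c_j$ have opposite signs. Scale the pair in \eqref{eq:all} by $s=1/(p-\tilde p)$. The scaled vectors have sum $\nu$, and $s\eta\to0$, $sp\to c_j/(c_i+c_j)$ as $\la\to\infty$. So the scaled pair is a reflected pair, and \eqref{eq:all} holds by hypothesis.

Two distinct roots of the same sign belong to different functions $\ell_i,\ell_j$. Consider the curve $\{(p,\tilde p)\in\R^2:\ell_i(p)=\ell_j(\tilde p)\}$. Outside a large compact set it consists of four arcs, one in each quadrant. Let $\mathcal E$ be the part of the curve on which $\beta_X(\eta+p\nu,-\eta-\tilde p\nu,\ell_i(p))=0$. This set is semialgebraic of dimension at most one, so it is a finite graph. It is also real analytic, so an even number of half-branches meet at each of its points \cite{sul}. Hence each connected component of $\mathcal E$ has an even number of ends at infinity. We already know that the two arcs with $p\tilde p<0$ are ends of $\mathcal E$.

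Suppose $\min\ell_i<\min\ell_j$, and let $p_*$ be a point where $\ell_i$ is smallest. The line $p=p_*$ misses the curve, and each side of it contains one arc with $p\tilde p<0$ and one with $p\tilde p>0$. By parity, the arcs with $p\tilde p>0$ are also ends of $\mathcal E$. If $\min\ell_j<\min\ell_i$, we argue in the same way with a line $\tilde p=\text{const}$. This proves \eqref{eq:all}.

\subsection*{The first order system}

Consider a constant medium $(C,\rho)$ near the background. In case (M) we require $\rho\nu=\nu$, and we also write $\rho$ for its restriction to $\nu^\perp$. For real $\eta\perp\nu$ and $\la>0$, take fields
\[
u=e^{\eta\cdot x}(U+u_*\nu),\qquad v=e^{-\eta\cdot x}(V+v_*\nu),
\]
where $U,V,u_*,v_*$ are now functions of $x\cdot\nu$. In case (E) we set $u_*=v_*=0$, and in case (M) we take $U,V\perp\nu$. The expression
\[
\mathfrak b:=CDu\cdot Dv+\la\rho u\cdot v
\]
is bilinear in $(U,U',u_*)$ and $(V,V',v_*)$. For $z=(U,Z)$ and $\tilde z=(V,\tilde Z)$ put $\{z,\tilde z\}:=Z\cdot V-U\cdot\tilde Z$. We claim that the critical value of
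\begin{equation}\label{eq:legendre}
\mathfrak b-Z\cdot V'-U'\cdot\tilde Z
\end{equation}
with respect to $U',V'$, and in case (M) also $u_*,v_*$, is $\{\cN z,\tilde z\}$, where
\[
\cN=\cN(\eta,\la)=\begin{pmatrix}A&K\\ \la\rho-S&A^T\end{pmatrix}
\]
and the blocks are as follows.

In case (E), write $\odot$ for the symmetrized tensor product and define matrices $P,R,Q$ by
\[
PU\cdot V=C(\nu\odot U)\cdot(\nu\odot V),\quad RU\cdot V=C(\eta\odot U)\cdot(\nu\odot V),\quad QU\cdot V=C(\eta\odot U)\cdot(\eta\odot V).
\]
Then $\mathfrak b=PU'\cdot V'+RU\cdot V'-RV\cdot U'-QU\cdot V+\la\rho U\cdot V$. At the critical point $PU'+RU=Z$, and substitution proves the claim with
\begin{equation}\label{eq:blocksE}
K=P^{-1},\qquad A=-P^{-1}R,\qquad S=Q-R^TP^{-1}R .
\end{equation}

In case (M), put $j=\nu\times\eta$. Then
\[
\curl u=e^{\eta\cdot x}\big(\nu\times(U'-u_*\eta)+(j\cdot U)\nu\big),
\]
and the same formula with $-\eta$ in place of $\eta$ holds for $v$. Completing the square, we write
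\[
C(\nu\times y+\alpha\nu)\cdot(\nu\times y+\alpha\nu)=P(y-\alpha g)\cdot(y-\alpha g)+\gamma\alpha^2,\qquad y\perp\nu,
\]
with $P$ positive definite on $\nu^\perp$, $g\perp\nu$ and $\gamma>0$. The quantities $(P,g,\gamma)$ are smooth coordinates for $C$. At the critical point $U'=u_*\eta+(j\cdot U)g+P^{-1}Z$ and $\la u_*=-Z\cdot\eta$. Substitution proves the claim with
\begin{equation}\label{eq:blocksM}
K=P^{-1}-\la^{-1}\eta\eta^T,\qquad A=gj^T,\qquad S=\gamma jj^T .
\end{equation}

Suppose $(\la\rho+D^*CD)u=0$, and let $Z$ be the coefficient of $V'$ in $\mathfrak b$. The weak form of the equation says that the coefficient of $v_*$ is zero and that of $V$ is $Z'$. So $(U',u_*)$ takes its critical value, and $z'=\cN(\eta,\la)z$. In the same way a solution $v$ gives $\tilde z'=\cN(-\eta,\la)\tilde z$.

We now return to the background, and use a dot for the derivative with respect to $(C,\rho)$ in the direction $X$, extended complex linearly. In case (M) this direction is allowed, since $X_\rho\nu=G(\nu)X=0$. Differentiating the critical value of \eqref{eq:legendre} gives, for background solutions $u$ and $v$,
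\begin{equation}\label{eq:Ndot}
X_CDu\cdot Dv+\la X_\rho u\cdot v=\{\dot\cN z,\tilde z\}.
\end{equation}

Let $\eta$ satisfy \eqref{eq:minima} and let $\la$ be large. For each of the $2d$ roots $p$, the solutions \eqref{eq:u0} with $\kappa=\eta+p\nu$ give a space $E_p$ of eigenvectors of $\cN(\eta,\la)$ with eigenvalue $p$. The dimensions of these spaces add up to twice the rank of $\Gamma(\nu)$, which is the size of $\cN$. So $\cN$ is diagonalizable, with eigenspaces $E_p$. Likewise the solutions with $\kappa'=-\eta-\tilde p\nu$ give the eigenspaces $\tilde E_{\tilde p}$ of $\cN(-\eta,\la)$, with eigenvalues $-\tilde p$.

Since $A$ is odd in $\eta$, and $K,S$ are even and symmetric, we have $\{\cN(\eta,\la)z,\tilde z\}=-\{z,\cN(-\eta,\la)\tilde z\}$. The bracket is nondegenerate, so $E_p$ is exactly the annihilator of the spaces $\tilde E_{\tilde p}$ with $\tilde p\ne p$. By \eqref{eq:all} and \eqref{eq:Ndot}, $\dot\cN$ maps each $E_p$ into itself. Hence $\dot\cN\cN=\cN\dot\cN$. This identity is rational in $(\eta,\la)$, so it holds for all $\eta\perp\nu$ and $\la\ne0$. Its two left blocks are
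\begin{align}
\dot AA-A\dot A+\dot K(\la-S)-K(\la\dot\rho-\dot S)&=0,\label{eq:11}\\
(\la\dot\rho-\dot S)A-A^T(\la\dot\rho-\dot S)+\dot A^T(\la-S)-(\la-S)\dot A&=0.\label{eq:21}
\end{align}

\subsection*{Proof that $X=0$ in case (M)}

By \eqref{eq:blocksM}, the matrices $A,\dot A,S,\dot S$ annihilate $\eta$, and $\dot K$ does not depend on $\la$. Apply \eqref{eq:11} to $\eta$ and take the term independent of $\la$. This gives $(\dot\rho\eta\cdot\eta)\eta=0$ for all $\eta\perp\nu$, so $\dot\rho=0$. The coefficient of $\la$ in \eqref{eq:11} then gives $\dot K=0$, that is, $\dot P=0$.

The coefficient of $\la$ in \eqref{eq:21} now says that $\dot A=\dot gj^T$ is symmetric for every $j\perp\nu$, so $\dot g=0$. Finally \eqref{eq:11} reduces to $P^{-1}\dot S=0$, so $\dot\gamma=0$. Hence $X=0$.

\subsection*{Proof that $X=0$ in case (E)}

For every stiffness $C$, the symmetry of $\odot$ and \eqref{eq:blocksE} give
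\[
A(\eta)\nu=-\eta,\qquad S(\eta)\nu=0,\qquad A(\eta)\eta'=A(\eta')\eta\qquad(\eta,\eta'\perp\nu).
\]
Therefore $\dot A\nu=\dot S\nu=0$, and $\dot A(\eta)\eta'$ is bilinear and symmetric in $\eta,\eta'$. Apply \eqref{eq:11} to $\nu$ and take the term independent of $\la$. This gives $\dot A(\eta)\eta=0$, and by polarization $\dot A=0$. Now \eqref{eq:11} yields
\[
\dot K=\dot\rho K,\qquad\dot S=\dot\rho S .
\]
Apply \eqref{eq:21} to $\nu$ and take the term independent of $\la$. This gives $\dot\rho\,S(\eta)\eta=0$. But for $\eta\ne0$,
\[
S(\eta)\eta\cdot\eta=\min_{y\in\R^n}C_0(\eta\odot\eta+\nu\odot y)\cdot(\eta\odot\eta+\nu\odot y)>0 .
\]
So $\dot\rho=0$. Hence $\dot K=\dot A=\dot S=0$, and then $\dot P=\dot R=\dot Q=0$. In other words,
\[
X_C(\kappa\odot a)\cdot(\kappa\odot a)=0\qquad\text{for all }\kappa,a\in\R^n .
\]
Replace both $\kappa$ and $a$ by $\kappa+ta$ and take the coefficient of $t^2$. We get $X_C(\kappa\odot\kappa)\cdot(a\odot a)=0$. The matrices $\kappa\odot\kappa$ span the symmetric matrices, so $X_C=0$. This completes the proof of Lemma \ref{lem:reflected}. \qed

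\section{The support estimate}

Here is the result used at the end of Section \ref{sec:main}. It does not involve the differential equation.

\begin{proposition}\label{prop:support}
Let $f$ be a smooth, compactly supported, vector valued function which vanishes on $x\cdot\nu\ge0$, and let $M(t)=\|e^{t\,x\cdot\nu}f\|$. Suppose \eqref{eq:key} holds for some $\vartheta\in(0,1)$, $\delta>0$, integer $N\ge0$ and nonzero polynomial $q$. Then $f=0$ on $x\cdot\nu>-\delta'$ for some $\delta'>0$.
\end{proposition}

\begin{proof}
Put $M_*(t)=\max\{M(t),e^{-\delta t}\}$ and $\Lambda=M_*(\vartheta\tau)^{1/\vartheta}$. The right side of \eqref{eq:key} is at most $2\Lambda\tau^N\jb{\xi}^N$.

We begin by removing $q$, with the division argument of Malgrange \cite{mal}. Let $q_1(\xi,\tau)$ be the part of $q$ of highest degree in $\xi$. Choose a real unit vector $v$ with $q_1(v,\cdot)\not\equiv0$. Then $|q_1(v,\tau)|\gtrsim1$ for large $\tau$. The entire function
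\[
g(z)=q(\xi+zv,\tau)\,\hat f\big(\tau\nu+i(\xi+zv)\big)
\]
has exponential type bounded in terms of the support of $f$, and $|g(z)|\lesssim\Lambda\tau^N\jb{\xi}^N\jb{z}^N$ for real $z$. Apply the Phragm\'en--Lindel\"of theorem to $g(z)/(z\pm i)^N$ in the upper and lower half-planes. This gives $|g(z)|\lesssim\Lambda\tau^N\jb{\xi}^N$ for $|z|=1$. By Jensen's formula, the mean of $\log|q(\xi+zv,\tau)|$ over this circle is at least $\log|q_1(v,\tau)|$. Since $\log|\hat f|$ is subharmonic in $z$, we obtain
\begin{equation}\label{eq:noq}
|\hat f(\tau\nu+i\xi)|\lesssim\Lambda\tau^N\jb{\xi}^N\qquad\text{for all $\xi\in\R^n$ and large }\tau .
\end{equation}

Next we use the smoothness of $f$ to gain decay in $\xi$. Fix $s\in(\vartheta,1)$ and an integer $J$ with $sN-(1-s)J\le-n$. The function $z\mapsto e^{z^2}\hat f(z\tau\nu+i\xi)$ is bounded on the strip $0\le\re z\le1$. On $\re z=0$ it is $O(\tau^J\jb{\xi}^{-J})$, because the Fourier transform of $f$ decays rapidly. On $\re z=1$ it is $O(\Lambda\tau^{2N}\jb{\xi}^N)$ by \eqref{eq:noq}. The three lines theorem gives
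\[
|\hat f(s\tau\nu+i\xi)|\lesssim\tau^{J+2N}\Lambda^s\jb{\xi}^{-n}.
\]
By Plancherel's theorem, $M(s\tau)\lesssim\tau^{J+2N}\Lambda^s$. Put $t=\vartheta\tau$ and $\gamma=s/\vartheta>1$. Since also $e^{-\delta\gamma t}\le M_*(t)^\gamma$, there are $N_1>0$ and $t_0\ge2$ such that
\[
M_*(\gamma t)\le t^{N_1}M_*(t)^\gamma,\qquad t\ge t_0 .
\]

Take logarithms, divide by $\gamma t$, and iterate. For all $k\ge1$ and $t\ge t_0$ we get
\[
\frac{\log M_*(\gamma^kt)}{\gamma^kt}\le\frac{\log M_*(t)}{t}+\sum_{j\ge0}\frac{N_1\log(\gamma^jt)}{\gamma^{j+1}t}\le\frac{\log\big(t^{N_2}M_*(t)\big)}{t},
\]
where $N_2$ does not depend on $k$ or $t$. The function $f$ vanishes to infinite order on $x\cdot\nu=0$, so $M_*(t)$ decays faster than any power of $t$. We can therefore fix $t$ so that the right side is a negative number $-\delta'$. Then $M(t_k)\le e^{-\delta't_k}$ for $t_k=\gamma^kt\to\infty$. For every $\delta''\in(0,\delta')$ it follows that
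\[
\|f\|_{L^2(\{x\cdot\nu>-\delta''\})}\le e^{\delta''t_k}M(t_k)\to0 .
\]
So $f=0$ on $x\cdot\nu>-\delta'$.
\end{proof}

\end{document}
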